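\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\Er}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\RR}{\mathcal R}
\newcommand{\Haus}{\mathcal H^{N-1}}
\newcommand{\eps}{\epsilon}
\newcommand{\hn}[1]{\llbracket #1\rrbracket}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Inv}{Inv}
\newtheorem{thm}{Theorem}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem*{nb}{Remark}

\title{\bf Finite measure and rectifiability of the set of characteristic points for semilinear wave equations in higher dimensions}
\author{Claude}
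\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $u$ be any blow-up solution of the subconformal focusing wave equation in $N\ge2$ space dimensions. We prove that its characteristic points, together with all the points where the profile is not a Lorentz transform of the ODE solution, form a countably $(N-1)$-rectifiable set of locally finite $(N-1)$-dimensional measure. At almost every point of this set, $u$ splits into at least two explicit solitons, aligned as in one space dimension. No symmetry, sign or genericity is assumed.
\end{abstract}

\section{Introduction}

This paper concerns the geometry of blow-up for
\begin{equation}\label{equ}
\partial_t^2u=\Delta u+f(u),\quad f(u)=|u|^{p-1}u,\qquad (u(0),\partial_tu(0))\in H^1\times L^2(\R^N),
\end{equation}
where $u$ is real-valued, $N\ge2$ and $1<p<\frac{N+3}{N-1}$. We set
\[
\gamma=\frac2{p-1},\qquad \alpha=\gamma-\frac{N-1}2>0 .
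\]
A solution which is not global has a maximal domain $D=\{0\le t<T(x)\}$, where $T$ is $1$-Lipschitz and $\inf T>0$ (see Alinhac \cite{Al}). A point $x_0$ is \emph{non-characteristic} if
\[
\liminf_{x\to x_0}\frac{T(x)-T(x_0)}{|x-x_0|}>-1,
\]
and \emph{characteristic} otherwise. The two sets of points are denoted by $\RR$ and $\mathcal S$. The behavior of $u$ near $(x_0,T(x_0))$ is read in the similarity variables
\[
w_{x_0}(y,s)=(T(x_0)-t)^\gamma u(x,t),\qquad y=\frac{x-x_0}{T(x_0)-t},\qquad s=-\log(T(x_0)-t),
\]
and in the space $\mathcal H$ with norm
\[
\|(q_1,q_2)\|_{\mathcal H}^2=\int_{|y|<1}\big(q_1^2+|\nabla q_1|^2-(y\cdot\nabla q_1)^2+q_2^2\big)\rho\,dy,\qquad\rho=(1-|y|^2)^\alpha .
\]
The ODE blow-up and its Lorentz transforms become the stationary solutions
\[
\kappa(d,y)=\kappa_0\frac{(1-|d|^2)^{\gamma/2}}{(1+d\cdot y)^\gamma},\qquad |d|<1,\quad \kappa_0^{p-1}=\gamma(\gamma+1).
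\]
Let $\RR_0$ be the set of $x_0\in\RR$ such that $(w_{x_0}(s),\partial_sw_{x_0}(s))$ converges in $\mathcal H$ to some $\pm(\kappa(d),0)$. The \emph{singular set} of the blow-up surface is
\[
\Sigma=\R^N\setminus\RR_0\ \supset\ \mathcal S .
\]

\bigskip

In one space dimension, Merle and Zaag obtained a complete description \cite{MZ07,MZ08,MZ12a,MZ12b}:\\
- {\it Geometry}: $\RR=\RR_0$, $T$ is $C^1$ on this set, and $\Sigma=\mathcal S$ is locally finite.\\
- {\it Behavior on $\mathcal S$}: $w_{x_0}$ splits into $k\ge2$ decoupled solitons $\pm\kappa(d_j(s))$.\\
Examples with any $k$ are due to C\^ote and Zaag \cite{CZ}, and radial solutions obey the same description away from the origin \cite{MZ11}.

When $N\ge2$, the self-similar solutions are not classified. Merle and Zaag \cite{MZ16,MZ15} proved that $\RR_0$ is open, that $T$ is $C^1$ on it, and that the sign of the profile is locally constant there. In \cite{MZ15} they ask whether the local finiteness of $\mathcal S$ persists in higher dimensions. Later works construct particular solutions \cite{MZ18} or study ODE-type surfaces (Kadar and Li \cite{KL}); see Zaag's survey \cite{Za}. Caffarelli and Friedman \cite{CF} had earlier treated data for which the whole surface is $C^1$.

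Since one-dimensional examples produce hypersurfaces of characteristic points, local finiteness has to be understood in the sense of the Hausdorff measure $\Haus$. Our main result proves it in this sense, for every solution.

\begin{thm}[Finite measure and rectifiability of the singular set]\label{th1}
For any blow-up solution of \eqref{equ}, the closed set $\Sigma$ is countably $(N-1)$-rectifiable, and
\[
\Haus(\Sigma\cap B)<\infty\quad\mbox{for every ball }B\subset\R^N .
\]
The same two properties hold for the graph of $T$ over $\Sigma$.
\end{thm}

To describe the solution on $\Sigma$, we use Lorentz invariant variables. Let $\langle(x,t),(x',t')\rangle=tt'-x\cdot x'$ and $\C=\{t<-|x|\}$. The set $\Hy=\{z\in\C\;|\;\langle z,z\rangle=1\}$ is the hyperbolic space, with distance $d$. Fix a smooth function $\chi:\R\to[0,1]$ with $\chi(t)=0$ for $t\le0$ and $\chi(t)=1$ for $t\ge\frac14\inf T$. For $X\in\bar D$, put
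\begin{equation}\label{defv}
v_X(\tau,z)=e^{-\gamma\tau}(\chi u)(X+e^{-\tau}z),\qquad(\tau,z)\in\R\times\Hy .
\end{equation}
In these variables, the functions $\kappa(d)$ become $Q_{z'}(z)=\kappa_0\cosh^{-\gamma}d(z,z')$ with $z'\in\Hy$. The corresponding solution of \eqref{equ} blows up on the hyperplane $z'^\perp$. If $\Pi\subset\R^{N+1}$ is a spacelike subspace of dimension $N-1$, that solution is invariant under translations by $\Pi$ exactly when $z'$ lies on the geodesic $\Hy\cap\Pi^\perp$.

\begin{thm}[One-dimensional behavior at almost every singular point]\label{th2}
There are $c=c(N,p)>0$ and a set $\Sigma'$ of Hausdorff dimension at most $N-1-c$ with the following property. Every $x\in\Sigma\setminus\Sigma'$ is characteristic. Moreover, if $X=(x,T(x))$, there are an integer $k\ge2$, a spacelike subspace $\Pi_X$ of dimension $N-1$, signs, and points $z_j(n)\in\Hy$ such that, as $n\to\infty$,
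\[
\Big\|v_X-\sum_{j=1}^k\pm Q_{z_j(n)}\Big\|_{L^{p+1}((n-1,n)\times\Hy)}\to0,\quad d(z_j(n),\Hy\cap\Pi_X^\perp)\to0,\quad d(z_i(n),z_j(n))\to\infty\ \ (i\ne j).
\]
For $\Haus$-almost every such $X$, $\Pi_X$ is the approximate tangent space to the graph of $T$ over $\Sigma$.
\end{thm}

Theorem \ref{th1}, the result of \cite{MZ15} and \cite[2.10.25, 4.5.11]{Fed} give at once:

\begin{coro}[Sections by lines, and the two signs]
Almost every line with a given direction meets $\Sigma$ in a locally finite set. The two open subsets of $\RR_0$ on which the profile is respectively positive and negative have locally finite perimeter.
\end{coro}

\begin{nb}
The exponent $N-1$ is optimal, since the solutions of \cite{MZ12a}, extended trivially in the other variables and cut off, have $\Haus(\mathcal S)>0$. We do not claim that $c$ is optimal. We also do not prove here that $T$ has a corner at the points of Theorem \ref{th2}.
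\end{nb}

\begin{nb}
Finiteness of the measure of a singular set is known for the semilinear heat equation (Vel\'azquez \cite{Ve}), for harmonic maps (Naber and Valtorta \cite{NV}) and for mean curvature flows with generic singularities (Colding and Minicozzi \cite{CM16}). The specific difficulty here is that the Lorentz group is not compact. At a characteristic point, the solitons leave every compact subset of $\Hy$. A set which is almost flat in the frame of a soliton may therefore have a very large Euclidean area, and square-summable flatness estimates as in \cite{NV} do not control that area.
\end{nb}

The proof rests on two facts, both expressed through the derivative of $v_X$ with respect to $X$. Call $X$ \emph{flat} at time $n$ if that derivative is exponentially smaller than its natural size in $N-1$ directions.\\
- The singular points which are not flat at time $n$ are covered by $Ce^{(N-1-c)n}$ balls of radius $e^{-n}$. The gain $e^{-cn}$ absorbs all the distortions due to the Lorentz frames.\\
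- The points which stay flat lie on sheets, and a sheet can only branch when energy is dissipated. This bounds the number of sheets.

Several tools are borrowed. The Lyapunov functional is due to Antonini and Merle \cite{AM}, and the a priori bounds follow the method of \cite{MZ03}. For the passage to $\Hy$, see Tataru \cite{Ta}. The decomposition into solitons is Lions' concentration-compactness \cite{Li}, used as Feireisl \cite{Fe} did for damped waves. The sorting of points according to their bad scales comes from Cheeger and Naber \cite{CN}, and Lemma \ref{dich} is a three-interval argument in the manner of Simon \cite{Si}. The use of translations as eigenfunctions in Lemma \ref{sol} is modelled on \cite{CM12}.

\bigskip

The paper has four more sections and two appendices:\\
- Section \ref{s2} sets up the equation on $\Hy$;\\
- Section \ref{s3} studies the dependence of $v_X$ on $X$;\\
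- Section \ref{s4} covers the points which are not flat;\\
- Section \ref{s5} measures the set of flat points and proves Theorems \ref{th1} and \ref{th2};\\
- the appendices contain the energy estimates.

\section{Behavior of solutions in hyperbolic variables}\label{s2}

Fix a closed ball $B\subset\R^N$. Let $\Gamma$ be the graph of $T$ over $B$, and $\Gamma_s$ its part over $\Sigma$. A \emph{vertex} is a point $X=(x,t)$ with $\dist(x,B)\le1$ and $\frac12\inf T\le t\le T(x)$. Constants may depend on $u$, $B$ and the parameters already fixed, but never on vertices or times. In compactness arguments, we pass freely to subsequences and omit their index. We set
\[
\beta=\min\big(\tfrac\alpha4,1\big),\qquad\theta=\min\big(p-1,\tfrac12\big),\qquad\nu=\tfrac\theta{64}.
\]

\subsection{Linear estimates and a priori bounds}

We identify $P=e^{-\tau}z\in\C$ with $(\tau,z)\in\R\times\Hy$, and use the product metric and the measure $d\tau\,dz$. Let $\varrho(P)=e^{-\tau}$, $o=(0,-1)\in\Hy$ and $r=d(z,o)$. If $v=\varrho^\gamma U$, equation \eqref{equ} for $U$ becomes
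\[
\mathcal Pv:=\partial_\tau^2v+2\alpha\partial_\tau v-\Delta_\Hy v+m_0v=f(v),\qquad m_0=\alpha^2-\tfrac{(N-1)^2}4 .
\]
Note that $-\Delta_\Hy+m_0\ge\alpha^2$. With $\partial_Y$ denoting the derivative in the direction $Y$, we have
\begin{equation}\label{diss}
\int|\partial_\tau v|^2d\tau\,dz=\int_\C|\partial_PU+\gamma U|^2\varrho^{2\alpha-2}dP .
\end{equation}
For $P=(\tau,z)$, let $L_z$ be the boost taking $o$ to $z$, and let $g_P=e^{-\tau}L_z$. This map is an isometry of $\R\times\Hy$ which commutes with $\mathcal P$. The size of $Y\in\R^{N+1}$ in the frame of $P$ is $|Y|_P=|g_P^{-1}Y|$, and
\begin{equation}\label{frames}
|Y|_{(\tau,z)}\le e^{\tau-\tau'+d(z,z')}|Y|_{(\tau',z')} .
\end{equation}
For integers $n$, we write
\[
S_n=(n-1,n]\times\Hy,\qquad\|\psi\|_n=\|\psi\|_{L^{p+1}(S_n)},\qquad\hn{\psi}_n=\sup_{j\le n}e^{-\beta(n-j)}\|\psi\|_j .
\]
Let $G$ be the forward solution operator of $\mathcal P$.

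\begin{lem}[The linear flow]\label{green}
If $F$ is supported in $S_j$ and $n\ge j$, then
\[
\|GF\|_{H^1(S_n)}\le Ce^{-2\beta(n-j)}\|F\|_{L^2},\qquad\|GF\|_n\le Ce^{-2\beta(n-j)}\|F\|_{L^{(p+1)/p}} .
\]
Moreover, $G$ is compact from $L^{(p+1)/p}(S_j)$ into $L^{p+1}$ of any bounded set.
\end{lem}
\begin{proof}
The kernel of $G$ in time is $e^{-\alpha\tau}A^{-1}\sin(\tau A)$, where $A^2=-\Delta_\Hy+m_0-\alpha^2\ge0$. This gives the first estimate. For $q=\frac{2(N+1)}{N-1}$, forward solutions of the wave equation satisfy the Strichartz inequality $\|\phi\|_{L^q(\R^{N+1})}\le C\|\Box\phi\|_{L^{q'}(\R^{N+1})}$ (see \cite{LS}). In our variables, it reads
\[
\|GF\|_{L^q(S_n)}\le Ce^{-\alpha(n-j)}\|F\|_{L^{q'}} .
\]
Since $2<p+1<q$, we conclude by interpolation. Compactness holds at the $L^2$ end by Rellich's theorem, and it is preserved by interpolation (Krasnosel'skii's theorem).
\end{proof}

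We will often meet the equation
\begin{equation}\label{lin}
\psi=G(\V\psi)+\Er,\qquad\mbox{where}\quad\sup_n\|\V\|_{L^{(p+1)/(p-1)}(S_n)}\le C .
\end{equation}
Cutting $S_{n+1}$ into a bounded number of slabs on which $\V$ is small, we see from Lemma \ref{green} that
\begin{equation}\label{crude}
\hn\psi_{n+1}\le C\big(\hn\psi_n+\|\Er\|_{n+1}\big).
\end{equation}

We say that the integer $n$ is \emph{$\delta$-calm} for $X$ if
\[
n\ge1/\delta\quad\mbox{and}\quad\|\partial_\tau v_X\|_{L^2(|\tau-n|<1/\delta)}\le\delta .
\]

\begin{lem}[A priori bounds]\label{apriori}
The following hold for all vertices $X$.\\
(i) $\|v_X\|_{H^1(S_n)}+\|\partial_\tau v_X\|_{L^2(\R\times\Hy)}\le C$, and $\|v_X-Gf(v_X)\|_n\le Ce^{-2\beta n}$.\\
(ii) For each $\eps>0$, there is $\delta>0$ such that, if $a\le b$ are $\delta$-calm and $\varphi:\Hy\to[0,1]$ is Lipschitz, then
\[
\int_{S_b}\varphi|v_X|^{p+1}\le\int_{S_a}\varphi|v_X|^{p+1}+\eps+C(b-a+1)\|\nabla\varphi\|_\infty .
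\]
\end{lem}
\begin{proof}See Appendix \ref{appA}.\end{proof}

We list some consequences, which will be used freely.\\
- Each vertex has at most $K(\delta)<\infty$ nonnegative integers which are not $\delta$-calm.\\
- By interpolation between $L^2$ and $H^1$, calm times are times of slow change. Given $L$ and $\eps$, if $\delta$ is small and $n$ is $\delta$-calm, then
\begin{equation}\label{slow}
\|v_X(\cdot+t,\cdot)-v_X\|_{L^{p+1}(|\tau-n|<L)}\le\eps\quad\mbox{for }|t|\le L .
\end{equation}
- For fixed $n$, $v_X$ vanishes in $\{\tau\le n\}$ outside a fixed bounded set, and $X\mapsto v_X\in H^1(\tau<n)$ is uniformly continuous. Hence, by (ii), the limit
\[
\Theta(X)=\lim_{n\to\infty}\|v_X\|_n^{p+1}
\]
exists and is upper semicontinuous in $X$.\\
- The difference $\psi=v_{X_2}-v_{X_1}$ solves \eqref{lin} with $\|\Er\|_n\le Ce^{-2\beta n}$ and
\begin{equation}\label{pot}
\V=\int_0^1f'\big((1-\xi)v_{X_1}+\xi v_{X_2}\big)d\xi .
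\end{equation}
- Along any sequence $(X,P)$ with $\tau(P)\to\infty$, the functions $v_X\circ g_P$ converge, weakly in $H^1_{\rm loc}$ and strongly in $L^{p+1}_{\rm loc}$, to some $v=\varrho^\gamma U$ with $v=Gf(v)$. We call $v$, or $U$, the \emph{limit at $(X,P)$}. Thus $U$ is the limit of $\varrho(P)^\gamma(\chi u)(X+g_P\,\cdot)$.

\subsection{Solitons}

A \emph{soliton} is a nonzero solution $W\in H^1(\Hy)$ of $-\Delta_\Hy W+m_0W=f(W)$. By local elliptic estimates, $W$ is $C^2$ and tends to $0$ at infinity. With $U=\varrho^{-\gamma}W$, we define
\[
\Inv(W)=\{Y\in\R^{N+1}\;|\;\partial_YU=0\mbox{ in }\C\}.
\]
We also write $Q=Q_o$, $\mu_0=\int_\Hy Q^{p+1}$ and $\|W\|^2=\int_\Hy|\nabla W|^2+m_0W^2$.

\begin{lem}[Properties of solitons]\label{sol}
(i) $\Inv(W)$ is spacelike, and $\Inv(\pm Q_z)=z^\perp$. For any other soliton, $\dim\Inv(W)\le N-2$.\\
(ii) For all $V\in H^1(\Hy)$, we have $\int|V|^{p+1}\le\mu_0(\|V\|^2/\mu_0)^{(p+1)/2}$. If along a sequence $\|V\|^2$ and $\int|V|^{p+1}$ both tend to $\mu_0$, then the distance from $V$ to $\{\pm Q_z\}$ in $H^1$ tends to $0$. Every soliton satisfies $\int|W|^{p+1}\ge\mu_0$.\\
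(iii) The negative spectrum of $H=-\Delta_\Hy+m_0-f'(Q)$ is the simple eigenvalue $-(1+2\alpha)$.
\end{lem}
\begin{proof}
(i) If $Y\ne0$ is past causal and $\partial_YU=0$, then $U(P)=U(P+tY)\to0$ as $t\to\infty$, because $W$ is bounded. This is impossible. If $\dim\Inv(W)\ge N-1$, a Lorentz transformation reduces us to the case where $U$ depends only on $(x_1,t)$. Along the geodesic in the $(x_1,t)$ plane, $W$ then solves $W''=\gamma^2W-f(W)$ and tends to zero. Hence $W=\pm Q_z$.

(ii) and (iii). By concentration-compactness \cite{Li,MS}, minimizing sequences for $\|V\|^2/\|V\|^2_{L^{p+1}}$ are precompact up to isometries and multiplication by scalars. Let $W$ be a minimizer, normalized so as to be a soliton. The operator $H_W=-\Delta_\Hy+m_0-f'(W)$ is nonnegative on the orthogonal of $f(W)$, so it has at most one negative direction.

For any $Y$, write $\partial_YU=\varrho^{-\gamma-1}\phi(z)$. Then $H_W\phi=-(1+2\alpha)\phi$ and $e^{-r}\phi\in L^2$. Testing this equation with $\min(1,e^{R-r})^2\phi$, we get for $\phi_R=\min(1,e^{R-r})\phi$
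\[
\big((1+\alpha)^2-1\big)\int\phi_R^2\le\int f'(W)\phi_R^2 .
\]
Since $W\to0$ at infinity, $\phi_R$ is bounded in $L^2$. Thus $\phi\in L^2$, and then $\phi\in H^1$. The functions $\phi$ therefore span a line, so that $\dim\Inv(W)=N$ and $W=\pm Q_z$. All the assertions follow.
\end{proof}

\begin{lem}[Decomposition at calm times]\label{dec}
Along any sequence where $n$ is $\delta$-calm for $X$ and $\delta\to0$, there are solitons $W_1,\dots,W_k$, with $0\le k\le k_*$ and $k_*$ fixed, and points $z_j$ whose mutual distances tend to infinity, such that
\[
\Big\|v_X-\sum_jW_j\circ L_{z_j}^{-1}\Big\|_{n+i}\to0\quad\mbox{for each }i\in\mathbb Z .
\]
\end{lem}
\begin{proof}
The limit at $(X,(n,z))$ is independent of $\tau$, whatever the sequence $z$. So it is zero or a soliton. As long as the remainder does not tend to zero in $L^{p+1}$ uniformly on unit balls near $S_n$, we extract a new soliton, whose center moves away from the previous ones. The extracted terms are asymptotically orthogonal in $H^1(S_n)$, and their norms are bounded below. Hence the process stops after at most $k_*$ steps. The last remainder tends to zero in $L^{p+1}(S_n)$, because for any $A\subset S_n$ the local Sobolev inequality gives
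\begin{equation}\label{lions}
\int_A|\psi|^{p+1}\le C\sup_{P\in A}\|\psi\|^{p-1}_{L^{p+1}(B(P,1))}\,\|\psi\|^2_{H^1(|\tau-n|<2)} .
\end{equation}
The other slabs are handled by \eqref{slow}.
\end{proof}

We say that $n$ is \emph{$\delta$-ground} for $X$ if it is $\delta$-calm and $\|v_X-\sum_{j\le k}\pm Q_{z_j}\|_n\le\delta$ for some $k\le k_*$ and some \emph{centers} $z_j$ at mutual distances at least $1/\delta$.

\subsection{Active points and the density on $\Sigma$}

Fix $\eps_*>0$, small in terms of $\mu_0$ and the constant of Lemma \ref{green}. A point $P$ is \emph{active} for $X$ if $\|v_X\|_{L^{p+1}(B(P,1))}\ge\eps_0$. It is \emph{strongly active} if this norm is at least $2\eps_0$. By \eqref{lions}, we may choose $\eps_0$ so that
\begin{equation}\label{inactive}
\|v_X\|_{L^{p+1}(\{P\in S_n\,|\,P\text{ is not strongly active}\})}\le\eps_* .
\end{equation}
The active points of $S_n$ are covered by a bounded number of unit balls centered at active points. In Lemma \ref{dec}, they stay at bounded distance from the points $(n,z_j)$, and each $(n,z_j)$ stays at bounded distance from one of them.

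\begin{lem}[Motion of active points]\label{active}
There is $R_0$ such that the following hold for all vertices.\\
(i) If $P$ is active and $\tau(P)\ge R_0$, there is a strongly active $P'\in B(P,R_0)$ with $\tau(P')\le\tau(P)-1$.\\
(ii) For each $L$, there is $\delta$ with the following property. If $n$ is $\delta$-calm and $(\tau,z)$ is active with $|\tau-n|\le L$, then there is $z'\in B(z,R_0)$ such that $(\tau',z')$ is active whenever $|\tau'-n|\le L$.\\
(iii) For each $\eps>0$, active points satisfy $r\le\eps\tau+C_\eps$.
\end{lem}
\begin{proof}
If (i) fails, we obtain a limit $v\neq0$ with $v=Gf(v)$ and, by \eqref{lions}, $\|v\|_n\le\eps_*$ for $n\le-1$. Then
\[
\sup_{n\le-1}\|v\|_n\le C\eps_*^{p-1}\sup_{n\le-1}\|v\|_n ,
\]
so $v=0$ for $\tau\le-1$. By \eqref{crude}, $v=0$ everywhere, a contradiction. Item (ii) follows from (i) and \eqref{slow}.

For (iii), we go backward in time from the given point, with $L=R_0/\eps$. At calm times, we use (ii) to go back by $L$. At the other times, we use (i), and this happens a bounded number of times. Each step moves $z$ by at most $R_0$. We stop when $\tau$ is bounded, and there the support of $v_X$ is bounded.
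\end{proof}

\begin{prop}[A density gap]\label{gap}
We have $\Theta\ge\mu_0$ on $\Gamma$. Moreover, there is $c_*>0$ such that $\Theta\ge\mu_0+c_*$ on $\Gamma_s$.
\end{prop}
\begin{proof}See Appendix \ref{appB}.\end{proof}

By Lemma \ref{apriori}(ii), it follows that, for points of $\Gamma_s$, the decomposition of Lemma \ref{dec} is neither empty nor reduced to a single $\pm Q_z$.

Let $X\in\Gamma$. By Proposition \ref{gap} and Lemma \ref{active}(i), there is an active point with $n-R_0\le\tau\le n$ for each $n\ge R_0$. We may thus define two norms on $\R^{N+1}$:
\begin{align*}
\|Y\|_{X,n}&=\sup\{|Y|_P\;|\;P\mbox{ active},\ n-R_0\le\tau(P)\le n\},\\
\|Y\|^*_{X,n}&=\sup\{|Y|_P\;|\;P\mbox{ active},\ \tau(P)\le n\}.
\end{align*}
Lemma \ref{active} and \eqref{frames} give, for each $\eps>0$,
\begin{equation}\label{N1}
C_\eps^{-1}e^{(1-\eps)n}|Y|\le\|Y\|_{X,n}\le\|Y\|^*_{X,n}\le C_\eps e^{(1+\eps)n}|Y| .
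\end{equation}
They also show that, for each $L$, there is $\delta$ such that, with $C_0=e^{R_0}$,
\begin{equation}\label{N2}
\|Y\|_{X,i}\le C_0^{1+|i-j|/L}e^{i-j}\|Y\|_{X,j}\quad\mbox{if all integers between $i$ and $j$ are $\delta$-calm.}
\end{equation}

\section{Dependence of the solution on the vertex}\label{s3}

\subsection{A dichotomy near sums of ground states}

\begin{lem}[Growth rates of linear solutions]\label{dich}
Let $\lambda=\frac12$ or $\lambda>1$. There are $\eps>0$ and $C$ with the following property. Let $X,X_1,X_2$ be vertices. Assume that every integer $n\in[a,b]$ is $\eps$-ground for $X$ and satisfies $\hn{v_{X_i}-v_X}_n\le\eps$ for $i=1,2$. Let $\psi$ solve \eqref{lin} with the potential \eqref{pot}, where $\|\Er\|_n\le Ae^{\mu n}$ for all $n$ and some $\mu\in[-2,\lambda]$. Then, for $n\in[a,b]$,
\begin{align}
\hn\psi_n&\le Ce^{\lambda(n-a)}\big(\hn\psi_a+Ae^{\mu a}\big)&&\mbox{if }\lambda>1,\label{D1}\\
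\hn\psi_n&\le Ce^{(n-a)/2}\big(\hn\psi_a+Ae^{\mu a}\big)+Ce^{-(b-n)/2}\hn\psi_b&&\mbox{if }\lambda=\tfrac12 .\label{D2}
\end{align}
\end{lem}
\begin{proof}
Let $I$ be the set of integers of $[-1/\eps,0]$ if $\lambda>1$, and of $[-1/\eps,1/\eps]$ if $\lambda=\frac12$. We claim that, for small $\eps$ and $n\in[a,b]$,
\begin{equation}\label{three}
\hn\psi_n\le\frac12\max_{i\in I}e^{-\lambda i}\hn\psi_{n+i}+\frac1\eps\max_{i\in I}\|\Er\|_{n+i}.
\end{equation}
The lemma follows by applying \eqref{three} where $e^{-\lambda n}\hn\psi_n$ is maximal on $[a,b]$. Indeed, the values just outside $[a,b]$ are controlled by $\hn\psi_{a-i}\le e^{\beta i}\hn\psi_a$ and by \eqref{crude}.

Suppose that \eqref{three} fails along a sequence with $\eps\to0$. Translate $n$ to $0$ and normalize $\hn\psi_0=1$. For $i\in I$, we then have $\hn\psi_i\le2e^{\lambda i}$ and $\|\Er\|_i\le\eps$. By \eqref{slow} and \eqref{crude}, $\V-\sum_jf'(Q_{z_j})\to0$ in $L^{(p+1)/(p-1)}$ on each fixed slab. By Lemma \ref{green}, for each $j$ the functions $\psi\circ L_{z_j}$ converge in $L^{p+1}_{\rm loc}$ to a solution of
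\[
\phi=G(f'(Q)\phi),\qquad\|\phi\|_i\le2e^{\lambda i}.
\]
This holds for all $i$ if $\lambda=\frac12$, and for $i\le0$ if $\lambda>1$. As $f'(Q)\phi$ is in $L^2$ on slabs, we get $\|\phi\|_{H^1(S_i)}\le Ce^{\lambda i}$ and $\partial_\tau^2\phi+2\alpha\partial_\tau\phi+H\phi=0$.

We now use Lemma \ref{sol}(iii). The component of $\phi$ on the negative eigenfunction is a combination of $e^\tau$ and $e^{-(1+2\alpha)\tau}$, so it vanishes. The other component has a nonnegative, nonincreasing energy, which tends to $0$ as $\tau\to-\infty$. It is therefore constant in time, hence zero. Thus $\phi=0$.

It follows that $\V\psi\to0$ in $L^{(p+1)/p}(S_i)$ for each $i\le0$. By Lemma \ref{green} and the bound on $\hn\psi_i$ for large negative $i$, we obtain $\hn\psi_0\to0$. This is a contradiction.
\end{proof}

\subsection{A derivative with respect to the vertex}

The function $\partial_Yu$ is too rough for Lemma \ref{green}. We replace it by a difference quotient.

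\begin{lem}[First order expansion]\label{taylor}
There is $c_1>0$ and, for each $X\in\Gamma$, a linear map $Y\mapsto\psi_{X,Y}$ with the following properties.\\
(i) If $X+Y$ is a vertex, then $\hn{v_{X+Y}-v_X}_n\le C\|Y\|^*_{X,n}+Ce^{-\beta n}$.\\
(ii) If moreover $\|Y\|^*_{X,n}\le1$, then $\hn{v_{X+Y}-v_X-\psi_{X,Y}}_n\le C(\|Y\|^*_{X,n})^{1+\theta}+Ce^{-c_1n}$.\\
(iii) $\psi_{X,Y}$ solves \eqref{lin} with $\V=f'(v_X)$ and $\|\Er\|_n\le Ce^{(1-c_1)n}|Y|$. The seminorm
\[
\D_{X,n}(Y)=\hn{\psi_{X,Y}}_n
\]
is continuous in $X$ and satisfies $\D_{X,n}(Y)\le C_\eps e^{(1+\eps)n}|Y|$.\\
(iv) Suppose that, along a sequence, $P=(n,z)$, $n\to\infty$, $r(z)=o(n)$, $g_P^{-1}Y\to\eta$ and $\D_{X,n}(Y)\to0$. If the limit at $(X,P)$ is a soliton $W$, then $\eta\in\Inv(W)$.
\end{lem}
\begin{proof}
\step{Step 1: Weak norms at active points control the solution.}
Let $|\psi|_{-,P}$ be the supremum of $\int(\psi\circ g_P)\varphi$ over $\varphi\in C^2_c(B((0,o),1))$ with $\|\varphi\|_{C^2}\le1$. Let $\psi$ solve \eqref{lin} with $\V=f'(v_X)$. The compactness of $G$ and Ehrling's lemma give, for $P\in S_j$ and any $\eps>0$,
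\[
\|\psi\|_{L^{p+1}(B(P,1))}\le\eps\hn\psi_{j+1}+C_\eps\big(|\psi|_{-,P}+\hn\Er_{j+1}\big).
\]
We use this on the boundedly many balls covering the active points of $S_j$, and \eqref{inactive} elsewhere. Inserting the result in Lemma \ref{green} and using \eqref{crude}, we get
\beg\begin{equation}\label{smooth}
\hn\psi_n\le C\hn\Er_{n+1}+C\sup\{|\psi|_{-,P}\;|\;P\mbox{ active},\ \tau(P)\le n\}.
\end{equation}

\step{Step 2: Finite differences.}
Let $\psi=v_{X+Y}-v_X$ and $d_j=\hn\psi_j$. Then $\psi$ solves \eqref{lin} with $\V=f'(v_X)$ and, by Lemma \ref{green},
\begin{equation}\label{nonlin}
\|\Er\|_j\le Cd_j^{1+\theta}+Ce^{-2\beta j}.
\end{equation}
Let $\eta=g_P^{-1}Y$. Putting the translation on the test function, we find a linear form $l$, depending on $X$, $P$ and $\varphi$, such that
\begin{equation}\label{weak}
\int(\psi\circ g_P)\varphi=l(\eta)+O(\min(|\eta|,|\eta|^2)),\qquad|l(\eta)|\le C|\eta| .
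\end{equation}
In proving (i), we may assume that $y=\|Y\|^*_{X,n}$ is small. By \eqref{smooth}--\eqref{weak} and \eqref{crude}, there are $\eps'>0$ and $n_1$ such that, for $n_1\le j\le n$,
\[
\max_{i<j}d_i\le\eps'\quad\Longrightarrow\quad d_j\le C(y+e^{-\beta j})\le\eps' .
\]
For $j<n_1$, we have $d_j\le\eps'$ by continuity in the vertex. Item (i) follows by induction.

Now take finitely many vertices $X+Y_i$ and scalars $b_i$ with $\sum b_iY_i=0$. The linear terms in \eqref{weak} cancel, so that \eqref{smooth}, \eqref{nonlin} and (i) give
\begin{equation}\label{comb}
\hn{\textstyle\sum_ib_i(v_{X+Y_i}-v_X)}_n\le C\sum_i|b_i|\big((\|Y_i\|^*_{X,n})^{1+\theta}+e^{-\beta n}\big).
\end{equation}

\step{Step 3: Conclusion.}
Fix a basis $(e_i)$ of past timelike vectors, write $Y=\sum Y^ie_i$, and put $\ell_n=e^{-(1+\beta/2)n}$. For $n$ large enough that the points $X+\ell_ne_i$ are vertices, let
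\[
\psi^n=\sum_iY^i\,\frac{v_{X+\ell_ne_i}-v_X}{\ell_n},\qquad\psi_{X,Y}=\psi^n\ \mbox{ on }S_n .
\]
On the earlier slabs, we set $\psi_{X,Y}=0$. For $j\le n$, \eqref{comb} and \eqref{N1} give
\[
\|\psi^n-\psi^j\|_j\le C_\eps|Y|\big(\ell_j^\theta e^{(1+\theta+\eps)j}+e^{-\beta j}/\ell_n\big).
\]
Taking $c_1=\theta\beta/8$, we deduce that $\hn{\psi^n-\psi_{X,Y}}_n\le Ce^{(1-2c_1)n}|Y|$. By \eqref{nonlin} and (i), the same bound holds for $\|\psi^n-G(f'(v_X)\psi^n)\|_n$. This gives (iii).

Item (ii) follows from \eqref{comb} applied to $Y$ and the vectors $\ell_ne_i$, since $|Y|\le C_\eps e^{-(1-\eps)n}$ by \eqref{N1}.

In (iv), the functions $\psi^n\circ g_P$ converge in the sense of distributions to $\varrho^\gamma\partial_\eta U$. So $\partial_\eta U$ vanishes on $S_0$, and then everywhere by homogeneity.
\end{proof}

\subsection{Directions of invariance}

\begin{lem}[Number of invariant directions]\label{rank}
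Let $X\in\Gamma_s$ and $\eps>0$.\\
(i) There is $h=h(\eps)>0$ with the following property. If $n$ is $h$-calm and $\D_{X,n}\le h\|\cdot\|_{X,n}$ on a subspace $\Pi$, then $\dim\Pi\le N-1$. In case of equality, $n$ is $\eps$-ground.\\
(ii) For each $L$, there is $\delta=\delta(\eps,L)$ such that, if $n$ is $\delta$-calm for $X$, then some subspace $\Pi$ has the following properties. Its dimension is at most $N-1$, and at most $N-2$ if $n$ is not $\eps$-ground. If $n$ is $\delta$-calm for $X+Y\in\Gamma$ and $\|Y\|_{X,n}\le1$, then $Y$ is within $e^{-L}$ of $\Pi$ in the norm $\|\cdot\|_{X,n}$.
\end{lem}
\begin{proof}
We argue by contradiction and apply Lemma \ref{dec}. Put $g_j=g_{(n,z_j)}$. Choose linear isomorphisms $A$ such that $\sum_j|g_j^{-1}A\eta|^2=|\eta|^2$. Then $\|A\eta\|_{X,n}$ is comparable to $|\eta|$ along the sequence, and $g_j^{-1}A$ converges to some linear map $B_j$. Define
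\[
\Pi_\infty=\{\eta\;|\;B_j\eta\in\Inv(W_j)\mbox{ for all }j\}.
\]
The number $\langle B_j\eta,B_j\eta\rangle$ is independent of $j$, and the spaces $\Inv(W_j)$ are spacelike. Hence each $B_j$ is injective on $\Pi_\infty$. By Lemma \ref{sol}(i), $\dim\Pi_\infty\le N-2$ unless all the $W_j$ are of the form $\pm Q_z$.

In the latter case, $k\ge2$, and the Lorentz transformations $g_2^{-1}g_1$ are unbounded. The normalized first rows of these matrices yield a null vector $\zeta\ne0$ such that
\begin{equation}\label{null}
\xi\to\xi_\infty\mbox{ and }g_2^{-1}g_1\xi\mbox{ bounded}\quad\Longrightarrow\quad\langle\xi_\infty,\zeta\rangle=0 .
\end{equation}
So $B_1\Pi_\infty$ is a spacelike subspace of $\zeta^\perp$, and $\dim\Pi_\infty\le N-1$.

For (i), Lemma \ref{taylor}(iv) shows that the limit of $A^{-1}\Pi$ is contained in $\Pi_\infty$.

For (ii), take $\Pi=A\Pi_\infty$, and let $A^{-1}Y\to\eta$. Put $U_j=\varrho^{-\gamma}W_j$. Since $n$ is calm for both vertices, \eqref{diss} gives
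\[
\partial_PU_j+\gamma U_j=0=\partial_{P-B_j\eta}U_j+\gamma U_j\quad\mbox{on }\C\cap(B_j\eta+\C).
\]
This set meets every ray of $\C$, so $B_j\eta\in\Inv(W_j)$. Thus $\eta\in\Pi_\infty$, as required.
\end{proof}

Near a sum of ground states, the conclusion of (ii) improves exponentially.

\begin{lem}[Calm neighbors lie in almost invariant directions]\label{neigh}
There are $\eps_1,\delta_1,c_2>0$ and $C$ with the following property. Let $X,X+Y\in\Gamma$, and let $m,t$ be integers with $C\le t\le c_2m$. Assume that every integer of $[m-6t,m+2t]$ is $\eps_1$-ground for $X$ and $\delta_1$-calm for both vertices, and that
\[
\|Y\|^*_{X,m-it}\le e^{-(1-\nu)it}\quad\mbox{for }i=1\mbox{ and }i=6 .
\]
Then $\D_{X,m-t}(Y)\le Ce^{-(1+\theta/2)t}$.
\end{lem}
\begin{proof}
Let $a=m-6t$, $b=m+2t$, $\psi=v_{X+Y}-v_X$ and $d_n=\hn\psi_n$. Let $\eps_1$ be given by Lemma \ref{dich} for $\lambda=\frac12$. By Lemma \ref{taylor}(i), $d_a+e^{-\beta a}\le Ce^{-5t}$. Hence, if $d_n\le\eps_1$ on some interval $[a,b']\subset[a,b]$, then \eqref{D2} gives
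\begin{equation}\label{stop}
d_n\le Ce^{-t-(b-n)/2}+Ce^{-(b'-n)/2}d_{b'}\quad\mbox{for }n\in[a,b'].
\end{equation}
Suppose that $b'\le b$ is the first integer after $a$ with $d_{b'}>\eps_1/2$. Then $d_{b'}=\|\psi\|_{b'}$. Fix a large integer $I$. If $\delta_1$ is small, \eqref{slow} shows that $\|\psi\|_{b'-i}\in[\eps_1/4,\eps_1]$ for $0\le i\le I$. In particular $b'-I>a$, and \eqref{stop} at $n=b'-I$ is absurd when $I$ and $t$ are large.

Thus \eqref{stop} holds with $b'=b$, and $d_{m-t}\le Ce^{-3t/2}$. We conclude by Lemma \ref{taylor}(ii), since $(1+\theta)(1-\nu)\ge1+\theta/2$.
\end{proof}

\section{Size of the set of points which are not flat}\label{s4}

We say that $X\in\Gamma_s$ is \emph{$\sigma$-flat at $n$} if $\D_{X,n}(Y)\le e^{(1-\sigma)n}|Y|$ for all $Y$ in some subspace of dimension $N-1$. This section is devoted to the following estimate.

\begin{prop}[Covering of the points which are not flat]\label{cover}
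There are $c=c(N,p)>0$ and $\sigma>0$ such that, for large $n$, the points of $\Gamma_s$ which are not $\sigma$-flat at $n$ are covered by $Ce^{(N-1-c)n}$ balls of radius $e^{-n}$.
\end{prop}

We first show that flatness survives the times which are not calm.

\begin{lem}[Persistence of flatness]\label{persist}
Let $0<\sigma\le c_1/4$, let $n$ be large, and let $X\in\Gamma_s$. Assume that, for some $j\in[n/2,n]$, we have $\D_{X,j}\le e^{j-2\sigma n}|\cdot|$ on a subspace $\Pi$ of dimension $N-1$. Then $X$ is $\sigma$-flat at $n$.
\end{lem}
\begin{proof}
Let $\eps$ be given by Lemma \ref{dich} for $\lambda=1+\sigma$, and let $h=h(\eps)$. Suppose that $i^*\in[j,n]$ is the first integer at which the inequality $\D_{X,i}\le e^{i-\sigma n}|\cdot|$ fails on $\Pi$. By \eqref{crude} and \eqref{N1}, we have $\D_{X,i}\le h\|\cdot\|_{X,i}$ on $\Pi$ for $j\le i\le i^*$. By Lemma \ref{rank}(i), all but $K(h)$ of these integers are $\eps$-ground.

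We apply \eqref{D1} to $\psi_{X,Y}$ between the exceptional integers, and \eqref{crude} across them. Since $e^{(1-c_1)j}\le e^{j-2\sigma n}$, we obtain for $Y\in\Pi$
\[
\D_{X,i^*}(Y)\le Ce^{(1+\sigma)(i^*-j)}e^{j-2\sigma n}|Y|\le Ce^{i^*-3\sigma n/2}|Y| .
\]
This is a contradiction for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cover}]
\step{Step 1: Parameters and classes.}
Let $J=\lceil8N/\theta\rceil$. Choose $\eps$ such that $2\eps\le\eps_1$ and such that Lemma \ref{dich} holds with $2\eps$ for $\lambda=1+\nu$. Let $h=h(\eps)$. We then choose, in this order,
\[
L\mbox{ a large integer},\qquad\delta\mbox{ small},\qquad K=K(\delta),\qquad\vartheta\mbox{ small},\qquad\sigma=\min\big(\tfrac{\theta\vartheta}{200},\tfrac{c_1}4\big),
\]
and we take $n$ large. Below, the constants $C$ are independent of $L$, $\delta$ and $\vartheta$.

Cut $[0,n]$ into blocks $[iL,(i+1)L]$. For a given $X$, a block is \emph{good} if all integers of $[iL-\vartheta n,(i+1)L]$ are $\delta$-calm. A good block is a \emph{ground block} if $iL$ is $\eps$-ground. By \eqref{slow}, all its integers are then $2\eps$-ground.

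We sort the points which are not $\sigma$-flat at $n$ according to their integers in $[0,n]$ which are not $\delta$-calm, and to their ground blocks. There are at most $(n+2)^K2^{n/L}$ classes. Fix one class $\mathcal B$. The complement of its good blocks in $[0,n]$ consists of at most $K+1$ intervals, of total length at most $2(K+1)\vartheta n$.

\step{Step 2: Coverings by boxes.}
Let $X\in\mathcal B$, and let $j$ be in a good block. If $j-\vartheta n\le i\le j$, then \eqref{N2} gives
\begin{equation}\label{back}
\|\cdot\|_{X,i}\le C_0e^{-(1-\nu/2)(j-i)}\|\cdot\|_{X,j}.
\end{equation}
For earlier $i$, \eqref{N1} gives $\|\cdot\|_{X,i}\le\|\cdot\|_{X,j}$. Hence $\|\cdot\|^*_{X,j}\le C_0\|\cdot\|_{X,j}$.

A \emph{box at time $j$} is a set $\{X'\in\mathcal B\;|\;\|X'-X\|_{X,j}\le c_0\}$ with center $X\in\mathcal B$, where $c_0$ is a small constant. Let $X'$ be in this box. By Lemma \ref{taylor}(i), the strongly active points of $X'$ with $j-2R_0\le\tau\le j-1$ are active for $X$. By Lemma \ref{active}(i), it follows that $\|\cdot\|_{X',j}\le C\|\cdot\|_{X,j}$.

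Let $\mathcal N(j)$ be the least number of boxes at time $j$ covering $\mathcal B$. Suppose that $[j,j+\ell]$ is a union of good blocks. By \eqref{N2}, any subset of the above box whose diameter for $\|\cdot\|_{X,j}$ is at most $C^{-\ell/L}e^{-\ell}$ lies in a box at time $j+\ell$. We deduce the following rule. If each box at time $j$ lies within $e^{-\ell}$, for the norm of its center, of an affine subspace of dimension $d$, then
\begin{equation}\label{rule}
\mathcal N(j+\ell)\le C^{\ell/L}e^{d\ell}\mathcal N(j).
\end{equation}
By Lemma \ref{rank}(ii), \eqref{rule} holds on every good block with $d=N-1$. It holds with $d=N-2$ on those which are not ground.

\step{Step 3: A gain on ground intervals.}
Consider an interval $[m-6t,m+2t]\subset[n/2,n]$ made of ground blocks, where $t=J\ell$, $\ell$ is a multiple of $L$, and $8t\le\vartheta n$. We call it \emph{admissible} in either of two cases:\\
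(a) the next block is good and is not ground;\\
(b) $8t\ge\vartheta n/2$.\\
We claim that \eqref{rule} then holds on $[m,m+\ell]$ with $d=N-2$.

If not, some box at time $m$, with center $X$, contains points $X+Y_1,\dots,X+Y_{N-1}$ such that each $Y_i$ is at distance more than $e^{-\ell}$ from the span of the previous ones. Let $\Pi$ be the span of the $Y_i$. The coordinates of $Y\in\Pi$ in this basis are bounded by
\[
Ce^{N\ell}\|Y\|_{X,m}\le Ce^{\theta t/8}\|Y\|_{X,m}.
\]
By \eqref{back}, Lemma \ref{neigh} applies to each $Y_i$. We propagate its conclusion from $m-t$ to $b=m+2t$ by \eqref{D1} with $\lambda=1+\nu$. The term coming from $\Er$ is $O(e^{-c_1m/2})$, which is negligible for small $\vartheta$. We get
\[
\D_{X,b}(Y_i)\le Ce^{(2+3\nu-\theta/2)t}.
\]
By \eqref{back} again, $\|\cdot\|_{X,m}\le e^{-2(1-\nu)t}\|\cdot\|_{X,b}$. Altogether,
\[
\D_{X,b}\le Ce^{-\theta t/4}\|\cdot\|_{X,b}\quad\mbox{on }\Pi .
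\]
In case (a), we have $Ce^{-\theta t/4}\le h$ because $t\ge L$. By Lemma \ref{rank}(i), $b$ is $\eps$-ground, which is false. In case (b), \eqref{N1} gives $\D_{X,b}\le e^{b-2\sigma n}|\cdot|$ on $\Pi$. By Lemma \ref{persist}, $X$ is $\sigma$-flat at $n$, which is also false. This proves the claim.

\step{Step 4: Conclusion.}
Call \emph{run} a maximal interval of $[n/2,n]$ made of ground blocks.\\
- If a run is longer than $\vartheta n$, at least half of it is covered by disjoint admissible intervals of type (b).\\
- If its length is between $8JL$ and $\vartheta n$ and a good block follows it, then it ends with an admissible interval of type (a) covering at least half of it.\\
- If it is shorter than $8JL$ and a good block follows it, we attach it to that block, which is not ground.\\
- We disregard the other runs. There are at most $K+1$ of them, each of length at most $\vartheta n$.

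For small $\vartheta$, the runs we keep and the good blocks of $[n/2,n]$ which are not ground have total length at least $n/3$. So we may use $d=N-2$ in \eqref{rule} on disjoint intervals of total length at least $n/(48J)$. On the other good blocks, we use $d=N-1$. Across the intervals which are not good, and at both ends, we compare boxes with Euclidean balls by \eqref{N1}. This costs a total factor $e^{C(K+1)\vartheta n}$.

Summing over the classes, the number of balls of radius $e^{-n}$ that we need is at most
\[
(n+2)^K\,C^{n/L}\,e^{C(K+1)\vartheta n}\,e^{(N-1)n-n/(48J)} .
\]
With $L$ large and then $\vartheta$ small, this proves the proposition for $c=1/(50J)$.
\end{proof}

\section{Rectifiability and measure of the set of flat points}\label{s5}

From now on, $\sigma$ and $c$ are those of Proposition \ref{cover}. For large $n_0$, let $F_{n_0}$ be the closed set of the points of $\Gamma_s$ which are $\sigma$-flat at every $n\ge n_0$. No constant below depends on $n_0$. We fix $\omega>0$, small with respect to $\sigma$, $c_1$ and $c_2$, and such that $5\omega<c$.

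\subsection{The tangent space}

\begin{lem}[Limit of the flat directions]\label{plane}
For each $X\in F_{n_0}$, there is a subspace $\Pi_X$ of dimension $N-1$ such that, for all $n\ge n_0$ and all small $\eps>0$:\\
(i) $\D_{X,n}(Y)\le Ce^{(1-\sigma/2)n}|Y|$ for $Y\in\Pi_X$.\\
(ii) $\dist(Y,\Pi_X)\le C_\eps\big(e^{-(1-\eps)n}\D_{X,n}(Y)+e^{-\sigma n/2}|Y|\big)$ for all $Y$.\\
(iii) There is $\delta=\delta(\eps)$ such that, if $n$ is $\delta$-calm, then it is $\eps$-ground with $k\ge2$ centers $z_j$, and each $L_{z_j}^{-1}\Pi_X$ is $\eps$-close to a subspace of $\{t=0\}$.\\
(iv) $\Pi_X$ is spacelike. The Lorentz-orthogonal projection $\pi_X$ onto $\Pi_X^\perp$ satisfies $\|\pi_X\|\le C_\eps e^{\eps n_0}$.
\end{lem}
\begin{proof}
Let $\Pi_n$ be a subspace given by flatness at $n$, and let $h=h(1)$. Suppose that $n$ is $h$-calm. Given $Y\notin\Pi_n$, Lemma \ref{rank}(i) provides a vector $Z\in\Pi_n\oplus\R Y$ with $\D_{X,n}(Z)>h\|Z\|_{X,n}$. With \eqref{N1}, this yields
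\[
\dist(Y,\Pi_n)\le C_\eps e^{\eps n}\big(e^{-n}\D_{X,n}(Y)+e^{-\sigma n}|Y|\big).
\]
Consecutive $h$-calm integers $n<n'$ differ by at most $K(h)+1$. By \eqref{crude}, the last inequality at time $n'$ shows that $\Pi_n$ and $\Pi_{n'}$ are $C_\eps e^{-(\sigma-\eps)n}$-close. Hence these subspaces converge exponentially to some $\Pi_X$. Items (i) and (ii) follow for calm $n$, using the bound of Lemma \ref{taylor}(iii). They extend to all $n\ge n_0$ by comparison with the next calm integer.

Item (iii) follows by compactness from (i), \eqref{N1}, Lemma \ref{rank}(i) and Lemma \ref{taylor}(iv), since $\Inv(Q)=\{t=0\}$. Finally, we apply (iii) at the first calm integer after $n_0$. In the frame of a center, the projection has norm at most $2$. So (iv) follows from Lemma \ref{active}(iii).
\end{proof}

\begin{lem}[Invariance along $\Pi_X$]\label{along}
There is $\eps_2>0$ such that the following hold for $X\in F_{n_0}$ and $n\ge(1+2\omega)n_0$.\\
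(i) Let $X_1,X_2$ be vertices within $2e^{-(1-\eps_2)n}$ of $X$, with $X_2-X_1\in\Pi_X$. Then
\[
\hn{v_{X_2}-v_{X_1}}_i\le Ce^{-\eps_2n}\quad\mbox{for }n\le i\le(1+\eps_2)n .
\]
(ii) If $X'\in F_{n_0}$ is within $e^{-(1-\eps_2)n}$ of $X$, then $\|\pi_X-\pi_{X'}\|\le Ce^{-\eps_2n}$.
\end{lem}
\begin{proof}
We take $\eps_2$ small with respect to $\theta\omega$, and $j=\lfloor(1-\omega)n\rfloor\ge n_0$. By \eqref{N1}, Lemma \ref{taylor}(ii) and Lemma \ref{plane}(i),
\begin{equation}\label{early}
\hn{v_{X_2}-v_{X_1}}_j\le Ce^{-(1+\theta/2)\omega n}.
\end{equation}
Up to the time $(1-3\eps_2)n$, both $v_{X_1}$ and $v_{X_2}$ stay close to $v_X$ by Lemma \ref{taylor}(i). By Lemma \ref{plane}(iii), we may use \eqref{D1} with $\lambda=1+\theta/4$ from $j$ to that time, except at a bounded number of integers. At these integers, and afterwards, we use \eqref{crude}. The resulting bound is $Ce^{-\theta\omega n/4+C\eps_2n}$, which gives (i).

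For (ii), let $Z\in\Pi_X$ be a unit vector. Apply \eqref{early} to $X_1=X'-(0,3e^{-n})$ and $X_2=X_1+e^{-n}Z$, which both lie in the past of $X'$. Lemma \ref{taylor}(ii), now used at $X'$, gives $\D_{X',j}(e^{-n}Z)\le Ce^{-(1+\theta/2)\omega n}$. By Lemma \ref{plane}(ii), $\dist(Z,\Pi_{X'})\le Ce^{-\theta\omega n/4}$. We conclude with Lemma \ref{plane}(iv).
\end{proof}

\begin{prop}[Rectifiability]\label{rect}
The set $F_{n_0}$ is countably $(N-1)$-rectifiable, with approximate tangent space $\Pi_X$ almost everywhere.
\end{prop}
\begin{proof}
Let $\delta\le\min(\delta_1,\delta(\eps_1))$. The set $F_{n_0}$ is the union, over $n_1\ge n_0$, of the subsets on which all $n\ge n_1$ are $\delta$-calm. Take two points $X$ and $X+Y$ in one of these subsets, with $e^{-m-1}<|Y|\le e^{-m}$ and $m$ large. By \eqref{N1}, Lemma \ref{neigh} applies with $t=\lfloor\omega m\rfloor$. Lemma \ref{plane}(ii) at time $m-t$ then gives
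\[
\dist(Y,\Pi_X)\le C|Y|^{1+\theta\omega/4}.
\]
Thus the subset is tangent to $\Pi_X$ at each of its points $X$. We conclude by the classical cone criterion \cite[Lemma 15.13]{Ma}.
\end{proof}

\subsection{The number of sheets}

\begin{prop}[Transversal sections are finite]\label{count}
Let $c_3>0$, and let $\Lambda$ be a two-dimensional subspace of $\R^{N+1}$. Let $A\subset F_{n_0}$ have diameter at most $2e^{-n_0}$ and be contained in a translate of $\Lambda$. Assume that
\[
\dist(Y,\Pi_X)\ge c_3|Y|\quad\mbox{for all }X\in A\mbox{ and }Y\in\Lambda .
\]
Then $A$ has at most $Ce^{5\omega n_0}$ elements.
\end{prop}
\begin{proof}
\step{Step 1: Two solitons can be followed at all times.}
Fix a small $\eps$, and let $\delta$ be given by Lemmas \ref{plane}(iii) and \ref{apriori}(ii). For $X\in A$ and each $\delta$-calm $n\ge n_0$, let $Z_n$ be a corresponding set of centers. Each center carries a mass $\int|v_X|^{p+1}$ close to $\mu_0$.

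Let $a<b$ be consecutive $\delta$-calm integers, so that $b-a\le K(\delta)+1$. We apply Lemma \ref{apriori}(ii) with $\varphi=1$ on $B(z,2R)$ and $\varphi=0$ outside $B(z,3R)$. For $R\ge R_*$, with $R_*$ large, this gives
\[
\#\big(Z_b\cap B(z,R)\big)\le\#\big(Z_a\cap B(z,4R)\big).
\]
So each point of $Z_b$ is within $4R_*$ of a point of $Z_a$. If two points of $Z_b$ select the same point of $Z_a$, the inequality with $R=4R_*$ provides a second one. Therefore, two distinct points of $Z_b$ are always within $20R_*$ of two distinct points of $Z_a$.

Going backward from large times and using a diagonal argument, we obtain points $z^1_X(n)\ne z^2_X(n)$ in $Z_n$ for all $\delta$-calm $n\ge n_0$. At the other integers, we use the values at the next calm one. These two \emph{tracks} move by at most $20R_*$ in each unit of time, and they satisfy $r\le\eps'n+C_{\eps'}$ for all $\eps'>0$. We define
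\[
[Y]_{X,n}=\max_{i=1,2}|\pi_XY|_{(n,z^i_X(n))}.
\]
Since $|\pi_XY|\ge\dist(Y,\Pi_X)$, we have for $Y\in\Lambda$
\begin{equation}\label{N3}
C_{\eps'}^{-1}e^{(1-\eps')n}|Y|\le[Y]_{X,n}\le C_{\eps'}e^{(1+\eps')n}|Y| .
\end{equation}
For $X,X'\in A$, we say that $X'$ is \emph{$R$-close to $X$ at time $n$} if
\[
[X'-X]_{X,n}\le R\quad\mbox{and}\quad d(z^i_X(n),z^i_{X'}(n))\le R\quad\mbox{for }i=1,2 .
\]
Only times $n\ge n_1=\lceil(1+2\omega)n_0\rceil$ will be considered.

\step{Step 2: No point separates from a calm point.}
We claim that there is $R_1$ such that, for every $R_2$, there is $\delta_2$ with the following property:
\begin{equation}\label{key}
\begin{array}{l}
\mbox{if $n$ is $\delta_2$-calm for $X$, and $X'$ is $R_2$-close to $X$ at time $n$,}\\
\mbox{then $X'$ is $R_1$-close to $X$ at time $n$.}
\end{array}
\end{equation}
No calmness is required of $X'$.

Consider a sequence with $\delta_2\to0$, and put $Y=X'-X$. By Lemma \ref{plane}(iii), there are points $z_1,z_2$ with $d(z_1,z_2)\to\infty$ such that the limit at $(X,(n,z_i))$ is $\pm Q$. They lie within a distance $R_Q$ of $z^1_X(n)$ and $z^2_X(n)$ respectively, where $R_Q$ depends only on $Q$. Let $g_i=g_{(n,z_i)}$. The subspaces $g_i^{-1}\Pi_X$ converge to spacelike subspaces $\Pi_i$, and $g_i^{-1}\pi_XY\to\eta_i\in\Pi_i^\perp$.

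We first check that $\eta_1$ is null or zero. Let $\zeta$ be as in \eqref{null}. On $\Pi_X$, the norms $|g_1^{-1}\cdot|$ and $|g_2^{-1}\cdot|$ are both comparable to the Lorentz length. Hence \eqref{null} shows that $\zeta\in\Pi_1^\perp$, and also that $\langle\eta_1,\zeta\rangle=0$. Since $\Pi_1^\perp$ is a Lorentzian plane, $\eta_1\in\R\zeta$. The same argument applies to $\eta_2$.

Fix $i$, and write $g=g_i$, $\eta=\eta_i$. Let $U=\pm\kappa_0(-t)^{-\gamma}$ be the limit at $(X,(n,z_i))$, and let $\hat v=\varrho^\gamma\hat U$ be the limit at $(X',(n,z_i))$. For $\xi\in\C\cap(\eta+\C)$, the points
\[
X_1=X+g\xi\quad\mbox{and}\quad X_2=X_1+(Y-\pi_XY)=X'+g(\xi-g^{-1}\pi_XY)
\]
are vertices, and they differ by an element of $\Pi_X$. By \eqref{N3}, Lemma \ref{along}(i) applies to them. In the limit, it gives $U(\xi+P)=\hat U(\xi-\eta+P)$ for $P\in\C$. Thus
\[
\hat U(\cdot-\eta)=U\quad\mbox{on }\C\cap(\eta+\C).
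\]
Suppose that $\eta\neq0$ is past directed. Then $\hat U=U(\cdot+\eta)$ is bounded on $\C$, so $\hat v=O(e^{-\gamma\tau})$. But the track $z^i_{X'}$ has bounded jumps and carries a soliton at all calm times. So $\hat v$ has a fixed amount of mass on balls of fixed radius with $\tau\to\infty$. This is a contradiction.

Suppose that $\eta\ne0$ is future directed. By \eqref{diss},
\[
\int|\partial_\tau\hat v|^2\ge\int_\C|\partial_\eta U|^2\varrho(P-\eta)^{2\alpha-2}dP .
\]
On $\{|x|<|t|/2\}$ and near the origin, $\varrho(P-\eta)^2$ is comparable to $|t|$. The right-hand side is therefore at least a multiple of $\int_0^1t^{-2-\alpha}dt=\infty$. This contradicts Lemma \ref{apriori}(i).

Hence $\eta_1=\eta_2=0$. This means that $[Y]_{X,n}\to0$ and $\hat v=\pm Q$. In particular, $z^i_{X'}(n)$ is within $R_Q$ of $z_i$. This proves \eqref{key} with $R_1=2R_Q+1$.

\step{Step 3: Counting.}
Choose $R_2$ such that $R_1$-closeness at time $n$ implies $R_2$-closeness at time $n+1$. Let $\delta_2$ be given by \eqref{key}. A \emph{cluster at time $n$} is a subset of $A$ in which every point is $R_1$-close to every other one at time $n$.

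If $X'$ is $R_2$-close to $X$ at time $n$, then Lemma \ref{along}(ii) and \eqref{N3} show that the norms $[\cdot]_{X,n}$ and $[\cdot]_{X',n}$ are comparable on $\Lambda$. Hence the set of all such $X'$ is a union of at most $C_1$ clusters at time $n$, for some constant $C_1$.

We show by induction on $j$ that a finite cluster at time $n$ has at most $C_1^j$ elements, provided each of its points has at most $j$ integers larger than $n$ which are not $\delta_2$-calm. Choose $X$ in the cluster for which the first such integer $n'\in(n,\infty]$ is largest. By \eqref{key}, all the points of the cluster remain $R_1$-close to $X$ at all times in $[n,n')$.\\
- If $n'=\infty$, which is always the case when $j=0$, then \eqref{N3} shows that the cluster is $\{X\}$.\\
- If $n'<\infty$, the cluster splits into at most $C_1$ clusters at time $n'$. By the choice of $X$, each point has at most $j-1$ exceptional integers left, and the induction hypothesis applies.

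So every cluster has at most $C_1^{K(\delta_2)}$ elements. Finally, at time $n_1$ the tracks lie in the ball $r\le\eps'n_1+C_{\eps'}$, and $A$ lies in a disk of radius $2e^{-n_0}$. By \eqref{N3}, $A$ is a union of at most $Ce^{4\omega n_0+C\eps'n_0}$ clusters at time $n_1$. We conclude by taking $\eps'$ small.
\end{proof}

\subsection{Proof of Theorems \ref{th1} and \ref{th2}}

Let $\Gamma'$ be the set of the points of $\Gamma_s$ which fail to be $\sigma$-flat at infinitely many integers. By Proposition \ref{cover}, $\Gamma'$ has Hausdorff dimension at most $N-1-c$. Since $\Gamma_s\setminus\Gamma'$ is the increasing union of the sets $F_{n_0}$, Proposition \ref{rect} shows that $\Gamma_s$ is countably $(N-1)$-rectifiable.

Let $B'\subset\R^{N+1}$ be a ball of radius $e^{-n_0}$. For each $X$, one of the coordinate projections $\R^{N+1}\to\R^{N-1}$ has Jacobian at least $c_3=c_3(N)>0$ on $\Pi_X$. Its kernel $\Lambda$ then satisfies the transversality condition of Proposition \ref{count}. We split $F_{n_0}\cap B'$ accordingly, and apply the area formula \cite[3.2.20]{Fed} to each piece. Its projection lies in a ball of radius $e^{-n_0}$, and the multiplicity is bounded by Proposition \ref{count}. Hence
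\[
\Haus(F_{n_0}\cap B')\le Ce^{-(N-1-5\omega)n_0}.
\]
In particular, $\Haus(F_{n_*})<\infty$ for a fixed large $n_*$. For $n_0>n_*$, the points of $F_{n_0}\setminus F_{n_0-1}$ are not $\sigma$-flat at $n_0-1$. By Proposition \ref{cover},
\[
\Haus(\Gamma_s)\le\Haus(F_{n_*})+C\sum_{n_0>n_*}e^{(N-1-c)n_0}e^{-(N-1-5\omega)n_0}<\infty .
\]
Since $\Sigma\cap B$ is the projection of $\Gamma_s$ and $B$ is arbitrary, Theorem \ref{th1} is proved.

Now let $X=(x,T(x))\in\Gamma_s\setminus\Gamma'$. For any $\delta$, all large integers are $\delta$-calm. So Lemma \ref{plane}(iii) gives the decomposition of Theorem \ref{th2}, with $k=\Theta(X)/\mu_0\ge2$. The statement on tangent spaces is in Proposition \ref{rect}.

It remains to see that $x\in\mathcal S$. If $x\in\RR$, then $w_x(s)$ is bounded in $H^1(|y|<1)$ for large $s$, by \cite{MZ05}. Since $|v_X|^{p+1}d\tau\,dz=|w_x|^{p+1}\rho\,dy\,ds$ where $\chi=1$, the mass of $v_X$ on a unit ball at distance $r$ is then $O(e^{-2\alpha r})$. The centers $z_j(n)$ are therefore bounded, which is incompatible with $k\ge2$. Taking for $\Sigma'$ the union of the projections of the sets $\Gamma'$ over a countable family of balls, we obtain Theorem \ref{th2}.\qed

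\appendix
\section{Proof of Lemma \ref{apriori}}\label{appA}

Let $v=\varrho^\gamma u(X+\cdot)$, which is defined where $t>0$, so that $v_X=\chi v$. Let $w$ be the function in similarity variables centered at $X$. With $z=(y,-1)/\sqrt{1-|y|^2}$ and $b=\log\cosh r$, we have $\tau=s+b$ and
\[
V(z,s):=v(s+b,z)=(1-|y|^2)^{\gamma/2}w(y,s).
\]
By the Hardy inequality of \cite{MZ03}, $w\mapsto V$ is an isomorphism from the first factor of $\mathcal H$ onto $H^1(\Hy)$. The Lyapunov functional of \cite{AM} is
\[
E(s)=\frac12I+\frac12\|V\|^2-\frac1{p+1}\int_\Hy|V|^{p+1},\qquad I=\int(\partial_sw)^2\rho\,dy=\int_\Hy\frac{(\partial_sV)^2}{\cosh^2r}.
\]
Call $X$ \emph{clean} if $X+\bar\C$ meets the graph of $T$ at most at $X$. For such a vertex, $w$ is defined for all large $s$ and is continuous in $H^1\times L^2(|y|<1)$. By \cite{AM},
\[
E'=-2\alpha\int_\Hy(\partial_sV)^2\quad\mbox{and}\quad E\ge0 .
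\]
Hence $\int|\partial_\tau v|^2\le C$. This bound extends to all vertices by \eqref{diss} and Fatou's lemma, since the points of $D$ are clean.

Let $\Omega$ be the strip $0<t<\frac14\inf T$, where $u$ is bounded in $H^1\times L^2$. In $\Omega\cap\{\tau\ge n\}$, we have $1-|y|^2\le Ce^{-2n}$. Using the trace inequality on spheres, we get
\begin{equation}\label{strip}
\int_{\Omega\cap\{\tau\ge n\}}\Big(v^2+|v|^{p+1}+|\nabla V|^2+\frac{(\partial_\tau v)^2}{\cosh^2r}\Big)\le Ce^{-2\alpha n}.
\end{equation}
Moreover,
\[
\mathcal Pv_X-f(v_X)=\varrho^{\gamma+2}(2\chi'\partial_tu+\chi''u)+(\chi-\chi^p)f(v).
\]
On $S_n$, the first term is $O(e^{-\alpha n})$ in $L^2$, and the second is $O(e^{-\alpha n})$ in $L^{(p+1)/p}$. By Lemma \ref{green}, this gives the bound on $v_X-Gf(v_X)$.

Let $e=\frac12((\partial_\tau v)^2+|\nabla v|^2+m_0v^2)-\frac1{p+1}|v|^{p+1}$. The local conservation of energy and momentum for \eqref{equ} reads
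\[
\partial_\tau e-\operatorname{div}(\partial_\tau v\,\nabla v)=-2\alpha(\partial_\tau v)^2 .
\]
Take $\zeta\in C_c^\infty(-1,0)$ with $\zeta\ge0$ and $\int\zeta=1$. For real $n$, put $\zeta_n=\zeta(\tau-n)$ and $\xi_n=\int_\tau^\infty\zeta_n$. Testing with $\chi^2\xi_n\varphi$, which has compact support, we find
\begin{equation}\label{energy}
\mathcal I_\varphi(n):=\int\chi^2\zeta_n\varphi\,e=\int\partial_s(\chi^2)\xi_n\varphi\,\tilde e-2\alpha\int\chi^2\xi_n\varphi(\partial_\tau v)^2-\int\chi^2\xi_n\,\partial_\tau v\,\nabla v\cdot\nabla\varphi .
\end{equation}
Here $\tilde e=e+\partial_\tau v\,\nabla v\cdot\nabla b$ is the density of $E$, which is controlled by \eqref{strip}. Next, we multiply the equation by $\phi v$, where $\phi=\chi^2\zeta_n\varphi$:
\begin{equation}\label{virial}
\int\phi\big(|\nabla v|^2+m_0v^2-|v|^{p+1}\big)=\int\phi(\partial_\tau v)^2+(\partial_\tau\phi-2\alpha\phi)v\,\partial_\tau v-v\nabla v\cdot\nabla\phi .
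\end{equation}
Take $\varphi=1$. Then $|\mathcal I_1(n)|\le C$. We eliminate $|v|^{p+1}$ between $\mathcal I_1(n)$ and \eqref{virial}, and use $|\zeta'|\le C\sqrt\zeta$, \eqref{strip} and $-\Delta_\Hy+m_0\ge\alpha^2$. This gives
\[
\int\phi(|\nabla v|^2+v^2)\le C+C\Big(\int\phi v^2\Big)^{1/2},
\]
which completes the proof of (i).

For general $\varphi$, let $c_p=\frac12-\frac1{p+1}$. From \eqref{virial} and \eqref{energy}, we get respectively, for $a\le b$,
\begin{align*}
\mathcal I_\varphi(n)&=c_p\int\zeta_n\varphi|v_X|^{p+1}+O\big(\|\partial_\tau v_X\|_{L^2(S_n)}+\|\nabla\varphi\|_\infty+e^{-\alpha n}\big),\\
\mathcal I_\varphi(b)&\le\mathcal I_\varphi(a)+Ce^{-\alpha a}+C(b-a+1)\|\nabla\varphi\|_\infty .
\end{align*}
Together with \eqref{slow}, this proves (ii).\qed

\section{Proof of Proposition \ref{gap}}\label{appB}

We keep the notation of Appendix \ref{appA}, and enlarge $B$ when needed. Two results of Merle and Zaag \cite[Theorem 1 and Section 3.1]{MZ16} will be used.\\
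- {\it Non-degeneracy}: if $x\in\RR$, then $\|(w_x(s),\partial_sw_x(s))\|_{\mathcal H}$ is bounded away from zero.\\
- {\it Trapping}: there are $\bar\eps>0$ and $C$ such that the following holds for any global solution $(w,\partial_sw)$ which is continuous in $\mathcal H$. If at some time it is within $\eps\le\bar\eps$ of some $\pm(\kappa(d),0)$, then either it tends to $0$, or it converges to some $\pm(\kappa(d_\infty),0)$ and stays within $C\eps$ of that limit from that time on.

\step{Step 1: Good times at a clean point.}
Let $X\in\Gamma$ be clean. Letting $n\to\infty$ in \eqref{energy} with $\varphi=1$, we find $\lim E=c_p\Theta(X)$. Put $\Xi=I+\|V\|^2-\int|V|^{p+1}$, so that
\[
E=c_p(I+\|V\|^2)+\frac\Xi{p+1}.
\]
The second identity of \cite{MZ03} gives
\[
\frac d{ds}\int w\,\partial_sw\,\rho=2I-\Xi+O\big(\|V\|\,\|\partial_sV\|_{L^2}\big),\qquad\int w\,\partial_sw\,\rho=O\big(\|V\|\,\|\partial_sV\|_{L^2}\big).
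\]
We integrate it against $\zeta(s-n)$, and recall that $I\le\|\partial_sV\|_{L^2}^2\in L^1(ds)$. We first find that $\int\zeta(s-n)\|V\|^2ds$ is bounded, and then that $\int\zeta(s-n)\Xi\,ds\to0$. So, along some sequence $s_n\to\infty$,
\begin{equation}\label{goodtimes}
I+\|V\|^2\to\Theta(X)\quad\mbox{and}\quad\int|V|^{p+1}\to\Theta(X).
\end{equation}
By Lemma \ref{sol}(ii), either $\Theta(X)=0$ or $\Theta(X)\ge\mu_0$. At a clean non-characteristic point, the first case is excluded by non-degeneracy.

\step{Step 2: The lower bound at clean points.}
Let $X=(x_0,T(x_0))$ be clean. For $0<\delta<1$, let $x_\delta$ minimize $T(x)+\delta|x-x_0|$. Then $T(x)\ge T(x_\delta)-\delta|x-x_\delta|$ for all $x$, so $x_\delta$ is clean and non-characteristic. As $\delta\to1$, any limit point $\bar x$ of $x_\delta$ satisfies $T(\bar x)+|\bar x-x_0|\le T(x_0)$, so that $\bar x=x_0$. By upper semicontinuity, $\Theta(X)\ge\mu_0$.

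\step{Step 3: Every point is clean.}
Suppose that $X'\in\Gamma$ is not clean. Let $X$ be a point of the graph in $X'+\bar\C$ with least time. Then $X$ is clean, and $X'-X$ is a nonzero future null vector. By Step 2 and Lemma \ref{dec}, there are points $P$ with $\tau(P)\to\infty$ such that the limit at $(X,P)$ is a soliton $W$. The null vectors $\eta=g_P^{-1}(X'-X)$ satisfy $|\eta|\to\infty$, by Lemma \ref{active}(iii).

Let $U=\varrho(P)^\gamma(\chi u)(X+g_P\,\cdot)$. On a compact set $\mathcal K\subset\C$, the function $\varrho(\cdot-\eta)^2$ is comparable to $|\eta|$. The bound on \eqref{diss} for the vertex $X'$ thus gives
\[
\int_{\mathcal K}|\partial_{P'-\eta}U+\gamma U|^2dP'\le C|\eta|^{1-\alpha}.
\]
Dividing by $|\eta|^2$, we see that the null vector $\lim\eta/|\eta|$ belongs to $\Inv(W)$. This contradicts Lemma \ref{sol}(i). Hence $\Theta\ge\mu_0$ on $\Gamma$.

\step{Step 4: The gap.}
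Let $X=(x_0,T(x_0))$ satisfy $\Theta(X)<\mu_0+c_*$. If $c_*$ is small, \eqref{goodtimes} and Lemma \ref{sol}(ii) show that the trapping result applies at some time $s_n$. Since $\Theta(X)>0$, $w_{x_0}$ converges to some $\pm\kappa(d)$.

It remains to prove that $x_0\in\RR$. Let $\eps>0$. Since $X$ is clean, $(w_x(s),\partial_sw_x(s))$ is continuous in $x$ at $x_0$ for fixed $s$. By trapping, $w_x(s)$ is therefore within $\eps$ of $\pm\kappa(d)$ for all large $s$, uniformly for $x$ near $x_0$.

Suppose that $x_0\in\mathcal S$. Then there are points $X+Y$ of the graph such that $Y\to0$ and $Y/|Y|$ tends to a past null vector $\eta$. Put $P=(-\log|Y|,o)$. The limits at $(X,P)$ and at $(X+Y,P)$ are both equal to
\[
U=\pm\kappa_0(1-|d|^2)^{\gamma/2}(-t+d\cdot x)^{-\gamma}.
\]
Thus $U(\cdot+\eta)=U$ on $\C$, which is false because $|d|<1$. So $x_0\in\RR_0$.\qed

\end{document}
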